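\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lessapprox}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\newcommand{\psum}{\sideset{}{'}\sum}

\begin{document}
\title{Primes with nonrepetitive digits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Call an integer nonrepetitive if no block of its decimal digits is immediately
followed by a copy of itself. We prove that infinitely many primes are
nonrepetitive, and we count them asymptotically. The formula extends, in every
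base, to integers avoiding any sufficiently sparse family of blocks, finite or
infinite.

The main ingredient is a Type II estimate for sets of dimension at least $18/19$
which split into few sumsets wherever their digits are cut. It requires no
$\ell^1$ bound for the Fourier transform. Instead we reduce to the correlations
of the set with its dilates, and decompose these according to a conductor
dividing a power of the base.
\end{abstract}
\maketitle

\section{Introduction}
A word is \emph{nonrepetitive}, or square-free, if it has no factor $uu$ with $u$
non-empty. Let $\N$ be the set of positive integers whose decimal expansion is
nonrepetitive, so that $1213\in\N$ while $113,21313\notin\N$. Thue \cite{Thue}
discovered that there are arbitrarily long nonrepetitive words on three letters.
On ten letters the number of such words of length $k$ has order $\lambda^k$, where
$8.87\le\lambda\le9$. Hence $\N$ has only $O(x^{0.955})$ elements up to $x$, and it
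is not clear that it should contain many primes.

Much is known about primes in digitally defined sets of positive density. Mauduit
and Rivat \cite{MR1,MR2} treated the sum of digits and the Rudin--Shapiro sequence,
M\"ullner \cite{Mullner} treated a wide class of automatic sequences, and M\"ullner
and Shubin \cite{MS} allowed several bases at once. Among sparse sets, Bourgain
\cite{Bourgain} and Swaenepoel \cite{Swaenepoel} prescribed a positive proportion
of the digits, and Maynard \cite{Maynard1,Maynard2} excluded certain digits
altogether. These sparse sets are defined by a separate condition on each digit, so
their Fourier transforms are explicit products. In $\N$ the digits interact at
every distance, and by the pumping lemma $\N$ has no infinite automatic subset. One
can find product sets inside $\N$, by dividing the digits into three classes and
letting the classes spell out one of Thue's words. This is a reasonable way to look
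for primes in a very large base, but in base $10$ classes of sizes $3,3,4$ give
only $O(x^{0.61})$ integers up to $x$.

We show that a nonrepetitive integer is as likely to be prime as any other integer
of its size. As far as we know, even the infinitude of primes in $\N$ was open.

\begin{thm}\label{thm:Main}
Let $\sigma=\log\lambda/\log 10$. As $x\to\infty$ we have
\[
\#\{p<x:\,p\in\N\}=(1+o(1))\frac{\#\{n<x:\,n\in\N\}}{\log x}
\asymp\frac{x^{\sigma}}{\log x}.
\]
With the appropriate exponent $\sigma$, the same holds for expansions without a
square $uu$ in any base $b\ge10$, without a cube $uuu$ in any base $b\ge5$, and
without a seventh power $u^7$ in any base $b\ge2$.
\end{thm}

More generally, let $\F$ be any set of non-empty words on $\{0,\dots,b-1\}$. Let
$L_n$ be the set of words of length $n$ with no factor in $\F$, let
$\lambda=\lim(\#L_n)^{1/n}$, and let $\N_\F$ be the set of positive integers whose
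base $b$ expansion has no factor in $\F$. We write $|y|$ for the length of a
word $y$.

\begin{thm}\label{thm:Forbidden}
Suppose that $\lambda=b^\sigma$ with $\sigma\ge18/19$, and that for some
$1<\lambda_0<\lambda$
\begin{equation}\label{eq:Sparse}
2\sum_{y\in\F}|y|\lambda_0^{-|y|}\le1-\frac1{\lambda_0}.
\end{equation}
Then for every $A>0$ we have
\[
\sum_{\substack{p<x\\p\in\N_\F}}\log p
=\frac{b}{\phi(b)}\#\{n<x:\,n\in\N_\F,\,(n,b)=1\}
+O_{A,\F}\Bigl(\frac{x^\sigma}{(\log x)^A}\Bigr).
\]
If $\F$ is invariant under permutations of the digits, then the main term may be
replaced by $\#\{n<x:\,n\in\N_\F\}$, which is $\asymp x^\sigma$.
\end{thm}

The sets $\N_\F\cup\{0\}$ are multiplicatively invariant in the sense of Glasscock,
Moreira and Richter, who asked about the dimension of the set of primes in such a
set \cite[Question 5.8]{GMR}; see \cite{Saavedra} for the corresponding question on
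residue classes. Theorem \ref{thm:Forbidden} answers this, with an asymptotic
formula, whenever its hypotheses hold and its main term has order $x^\sigma$. The
hypotheses hold, for instance, when $\F$ is any single decimal block. For a block
of length one the formula is the one predicted in \cite{Maynard1}.

Both theorems come from a criterion which makes no reference to words. Fix $b\ge2$,
$\sigma\in[18/19,1]$ and $C\ge1$, and let $Y\le X$ be powers of $b$. We call a set
of integers $\A\subseteq[0,Y)$ \emph{admissible of length $Y$} if the following hold.
\begin{enumerate}
\item[(A1)] For each power $B\le Y$ of $b$, there are at most $(\log X)^C$ distinct
non-empty sets among $\{c:\,a+Bc\in\A\}$, $0\le a<B$.
\item[(A2)] For each $i$, the elements of $\A$ show at most $(\log X)^Cb^{\sigma i}$
different blocks in any given $i$ consecutive digit positions.
\end{enumerate}

\begin{thm}\label{thm:Criterion}
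For each $A>0$ there is $A'=A'(A,b,C)$ with the following property. Let
$\A\subseteq[X/b,X)$ be admissible of length $X$, with all its elements coprime to
$b$. Suppose that
\begin{equation}\label{eq:SmallModuli}
\Bigl|\sum_{n\in\A,\,n<y}e\Bigl(\frac{an}{d}\Bigr)\Bigr|
\le\frac{X^\sigma}{(\log X)^{A'}}
\end{equation}
for all $y$, all $1<d\le(\log X)^{A'}$ and all $a$ with $(d,ab)=1$. Then
\[
\sum_{n\in\A}\Lambda(n)=\frac{b}{\phi(b)}\#\A
+O_{A,b,C}\Bigl(\frac{X^\sigma}{(\log X)^A}\Bigr).
\]
\end{thm}

The exponent $18/19$ was chosen to reach base $10$ and has not been optimized. Our
results say nothing about nonrepetitive primes in the bases $3\le b\le9$.

\section{Outline}
Long forbidden words are rare. For integers with $k$ digits we may therefore ignore
all those of length greater than a large multiple of $\log k$, and the resulting
set is admissible. Condition \eqref{eq:SmallModuli} is checked by altering single
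digits at well separated places. The real task is Theorem \ref{thm:Criterion}. The
large sieve gives Type I information up to $X^{2/5}$, and so by Vaughan's identity
it remains to bound
\[
\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_n\mathbf 1_\A(mn),\qquad
MN\asymp X,\quad X^{1/3}\ll M\le N.
\]
We separate $\mathbf 1_\A$ into a major arc part and a minor arc part.

For the minor arc part we confine $m$ to intervals of length $R\asymp M^{1/6}$. The
digits of $mn$ above $q\asymp NR$ then hardly depend on $m$, and Cauchy--Schwarz
removes them. This use of short differences is due to Mauduit and Rivat \cite{MR1}.
As $\A$ is sparse it costs a power of $X$, which we have to recover from the sums
\[
\sum_{h_1(m+r)-h_2m\equiv\ell\ (\mathrm{mod}\ q)}
F^\flat\Bigl(\frac{h_1}q\Bigr)\overline{F^\flat\Bigl(\frac{h_2}q\Bigr)},
\qquad r,|\ell|\le R,
\]
where $F^\flat$ is the Fourier transform of the remaining digits, restricted to the
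minor arcs. Taking absolute values of the terms would lose too much. However, the
map $h_1/q\mapsto h_2/q$ has a fixed point $\theta$ which depends only on $\ell/r$.
Measured from $\theta$ it is a dilation, and so it preserves the denominator $d$ of
$h_1/q-\theta$. When $d$ is large we cut the digits at a place adapted to $d$, and
the sumset structure saves about $d^{1/4}$. When $d$ is small, either $\ell/r$ has
large height and comes from few pairs $(r,\ell)$, or the frequencies lie in the
major arcs and do not occur.

The major arcs have denominators as large as a power of $X$. We treat them by
Dirichlet polynomials. Here the sumset structure is used again, to show that $\A$
has small correlation with $n^{it}$ and with characters whose conductor divides a
power of $b$.

\section{Notation}
Throughout, $X$ is a large power of $b$, $\Lg=\log X$ and $\kappa=1-\sigma\le1/19$.
The letter $\epsilon$ denotes a sufficiently small absolute constant, and $p$
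denotes a prime. Implied constants may depend on $b$, $C$, $\F$ and on an exponent
$A$ appearing in the same estimate. We write $f\la g$ for $f\ll\Lg^{O(1)}g$, with an
exponent depending only on $b$ and $C$, and $n\sim N$ for $N\le n<2N$. As usual
$e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. A star restricts a
sum to reduced residue classes. Position $j$ of an integer holds the coefficient of
$b^j$.

We write $d\mid b^\infty$ if $d$ divides a power of $b$; there are $\la1$ such
$d\le X^2$. The letters $d_1,d_2$ always denote integers with $(d_1,b)=1$ and
$d_2\mid b^\infty$. For an admissible set $\A$ of length $Y$ we put
\[
F_\A(\theta)=Y^{-\sigma}\sum_{n\in\A}e(-n\theta).
\]
By (A2) we have $\#\A\la Y^\sigma$. Thus $F_\A\la1$, and Parseval's identity gives
\begin{equation}\label{eq:Parseval}
\sum_{h\bmod Y}|F_\A(h/Y)|^2\la Y^\kappa.
\end{equation}

\section{Structure of the paper}
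Section \ref{sec:Words} deduces Theorems \ref{thm:Main} and \ref{thm:Forbidden} from
Theorem \ref{thm:Criterion}, and contains all the combinatorics on words. Section
\ref{sec:Decomposition} deduces Theorem \ref{thm:Criterion} from a Type I estimate,
Proposition \ref{prop:TypeI}, and a Type II estimate, Proposition \ref{prop:TypeII}.

The Type I estimate is derived in Section \ref{sec:TypeI} from Lemma
\ref{lem:Fractions}. In Section \ref{sec:TypeII} the Type II estimate is divided
into Propositions \ref{prop:Major} and \ref{prop:Minor}. Section \ref{sec:Fourier}
proves Lemma \ref{lem:Fractions} together with the other bounds we need for
exponential sums over admissible sets.

Proposition \ref{prop:Major} is proved in Section \ref{sec:Major}. Proposition
\ref{prop:Minor} is reduced in Section \ref{sec:Minor} to the correlation estimate
Proposition \ref{prop:Correlation}, which is proved in Section \ref{sec:Correlation}.

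\section{Basic estimates}
The following classical facts can be found in \cite{IK}. The Siegel--Walfisz theorem
gives, uniformly in $a$ and $d$,
\begin{equation}\label{eq:SW}
\sum_{n\le y,\ n\equiv a\ (\mathrm{mod}\ d)}\mu(n)\ll\frac{y}{(\log y)^A},
\end{equation}
and by the prime number theorem
\begin{equation}\label{eq:PNT}
\sum_{\substack{d\le y\\(d,b)=1}}\frac{\mu(d)}d\ll\frac1{(\log y)^{A}},\qquad
-\sum_{\substack{d\le y\\(d,b)=1}}\frac{\mu(d)\log d}d
=\frac b{\phi(b)}+O\Bigl(\frac1{(\log y)^{A}}\Bigr).
\end{equation}
If the points $\theta_i$ are $Z^{-1}$-spaced modulo $1$, the large sieve states that
\[
\sum_i\Bigl|\sum_{0\le n<Y}c_ne(n\theta_i)\Bigr|^2\le(Y+Z)\sum_n|c_n|^2.
\]
The Kusmin--Landau inequality states that $\sum_{n\in I}e(f(n))\ll1/\delta$ if $f'$
is monotonic and $\delta\le|f'|\le1/2$ on the interval $I$. If $c_m$ is supported on
the $m\sim M$ in one residue class modulo $d$, then the numbers $\log m$ are
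$\gg d/M$ apart, and the mean value theorem of Montgomery and Vaughan \cite{MV} gives
\begin{equation}\label{eq:MeanValue}
\int_{-T}^T\Bigl|\sum_mc_mm^{it}\Bigr|^2dt\ll\Bigl(T+\frac Md\Bigr)\sum_m|c_m|^2.
\end{equation}
We also record two elementary lemmas.

\begin{lem}[Splitting]\label{lem:Split}
Let $\A$ be admissible of length $Y$, and let $B\le Y$ be a power of $b$. Then $\A$
is a disjoint union of at most $\Lg^C$ sets $\A'+B\A''$, with $\A'$ and $\A''$
admissible of lengths $B$ and $Y/B$. In particular
$F_\A(\theta)=\sum F_{\A'}(\theta)F_{\A''}(B\theta)$.
\end{lem}
\begin{proof}
Call $\{c:\,a+Bc\in\A\}$ the follower set of $a$ at $B$. Let $\A''$ run over the
non-empty follower sets at $B$, and let $\A'$ consist of the $a<B$ with follower set
$\A''$. Both sets inherit (A2). Every follower set for $\A''$ is a follower set for
$\A$, and the follower set of an integer for $\A'$ is determined by its follower set
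for $\A$. This gives (A1).
\end{proof}

We refer to this as splitting $\A$ at $B$. The intersection of an admissible set with
an interval is admissible once $C$ is increased by $1$, since each endpoint at most
doubles the number of follower sets.

\begin{lem}[The cut adapted to a modulus]\label{lem:Cut}
Let $1<d\mid b^\infty$, and let $B=B(d)$ be the least power of $b$ for which
$Q=d/(d,B)$ is at most $B$. Then $Q\asymp B$ and $d^{1/2}\le B\ll d$. If $d\mid rq$,
where $q$ is a power of $b$ and $r\le q$, then $B\le q$ and $B\ll(rq)^{1/2}$.
\end{lem}
\begin{proof}
We have $d=(d,B)Q\le B^2$, so $B\ge b$. By minimality $B/b<d/(d,B/b)\le bQ\le bd$.
For the last claim let $B_0\le q$ be the least power of $b$ which is at least
$(rq)^{1/2}$. Then $d/(d,B_0)$ divides $rq/B_0\le B_0$, so $B\le B_0$.
\end{proof}

\section{Counting words and proof of Theorems \ref{thm:Main} and
\ref{thm:Forbidden}}\label{sec:Words}
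Assume the hypotheses of Theorem \ref{thm:Forbidden}, and put
$s=\sum_{y\in\F}|y|\lambda^{-|y|}$. By \eqref{eq:Sparse} we have $s+1/\lambda<1-s$.
Bounds like the next one are due to Pavlov \cite{Pavlov} and to Bui and Rosenfeld
\cite{BR}. We give a proof since the value of the constant matters to us.

\begin{lem}[Growth]\label{lem:Growth}
We have $\lambda^n\le\#L_n\le\lambda^n/(1-s)$ for all $n\ge0$.
\end{lem}
\begin{proof}
The lower bound holds as $\#L_n$ is submultiplicative. Let
$a_n=\max_{m\le n}\#L_m/\lambda^m$, and let $m$ attain the maximum. A concatenation
of two words of $L_m$ lies in $L_{2m}$ unless some $y\in\F$ crosses the junction,
and this happens for at most $\sum_y|y|a_n^2\lambda^{2m-|y|}$ pairs. Hence
$a_{2n}\ge(1-s)a_n^2$. If $(1-s)a_n>1$ for some $n$, iteration contradicts
$a_n^{1/n}\to1$.
\end{proof}

Fix $A>0$, let $k$ be large, and choose an integer $K\asymp\log k$ with
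$(\lambda_0/\lambda)^K\le k^{-A-2}$. Let $L_n'\supseteq L_n$ be the set of words of
length $n$ avoiding those $y\in\F$ with $|y|\le K$.

\begin{lem}[Truncation]\label{lem:Truncate}
For $n\le k$ we have $\#(L_n'\setminus L_n)\ll k^{-A-1}\lambda^n$.
\end{lem}
\begin{proof}
Let $a'=\max_{n\le k}\#L_n'/\lambda^n$. A word of $L_n'\setminus L_n$ consists of a
word of some $L_i$, a word $y\in\F$ with $|y|>K$, and a word of $L'_{n-i-|y|}$. Since
$\sum_{|y|>K}\lambda^{-|y|}\le k^{-A-2}$, there are $O(a'k^{-A-1}\lambda^n)$ such
words. With Lemma \ref{lem:Growth} this shows first that $a'\ll1$, and then the claim.
\end{proof}

\begin{lem}[Blocked positions]\label{lem:Blocked}
There is a constant $\rho<1$ such that the following holds for large $k$. Let $J$ be
a set of positions, any two more than $2K$ apart. For each $j\in J$ suppose we are
given a list of words $y$, each placed on an interval of length $|y|\le K$ containing
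$j$, such that $\sum\lambda^{-|y|}\le s+1/\lambda$ over the list. Call $w\in L_k'$
blocked at $j$ if it shows one of the listed words in its given place. Then for any
$J'\subseteq J$ there are $O(\rho^{\#J'}\lambda^k)$ words blocked at every $j\in J'$.
\end{lem}
\begin{proof}
Choose one listed word for each $j\in J'$. These occupy disjoint intervals and leave
$\#J'+1$ gaps, possibly empty. By Lemmas \ref{lem:Growth} and \ref{lem:Truncate}, a
gap of length $n$ can be filled in at most $(1+o(1))\lambda^n/(1-s)$ ways. On summing
over the choices we see that any $\rho>(s+1/\lambda)/(1-s)$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Forbidden} assuming Theorem \ref{thm:Criterion}]
We treat the integers $n<x$ with exactly $k$ digits, and sum over $k$ at the end. Put
$X=b^k$, so that $X^\sigma=\lambda^k$. By Lemma \ref{lem:Truncate} we may replace
$L_k$ by $L_k'$, and proper prime powers are negligible. So let $\A$ be the set of
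$n\in[X/b,X)$ with $n<x$, $(n,b)=1$ and expansion in $L_k'$. Then (A2) holds by Lemmas
\ref{lem:Growth} and \ref{lem:Truncate}. A non-empty follower set of $a$ at $B$ is
determined by the top $K$ of the $\log_bB$ digits of $a$, together with whether
$a<x\bmod B$. As $b^K=k^{O(1)}$, (A1) holds for some $C=C(A,\F)$.

We next verify \eqref{eq:SmallModuli}, for any fixed $A'$ and large $k$. At the cost of
$O(\lambda^{k/2})$ terms, the conditions on the size of $n$ may be replaced by a
condition on the digits in positions $\ge k/2$. We have $\|ab^j/d\|\ge1/d$ for all $j$,
and $\|b\xi\|=b\|\xi\|$ if $\|\xi\|<1/2b$. Hence every run of $O(\log d)$ positions
contains a $j$ with $\|ab^j/d\|\ge1/2b$. Choose a set $J\subseteq[1,k/2)$ of
$\lfloor k^{1/2}\rfloor$ such positions, any two more than $2K$ apart. Declare
$w\in L_k'$ blocked at $j$ if its digit there is $b-1$, or if increasing that digit by
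$1$ gives a word outside $L_k'$. This has the form required in Lemma \ref{lem:Blocked},
since each $y\in\F$ can be placed over $j$ in at most $|y|$ ways.

Fix all digits outside $J$. No word of length at most $K$ meets two positions of $J$,
so the digits in $J$ vary independently, each over its own set. If one of the resulting
words is not blocked at $j$, then the set at $j$ contains two consecutive digits. The
mean of $e(aib^j/d)$ over the digits $i$ in this set is then at most $1-c$ in modulus,
for some $c=c(b)\in(0,1)$. Therefore the sum in \eqref{eq:SmallModuli} is at most
\[
\sum_{w\in L_k'}\prod_{j\in J}\bigl(1-c+c\mathbf 1_{w\text{ blocked at }j}\bigr)
+O(\lambda^{k/2})\ll\lambda^k(1-c+c\rho)^{\#J}.
\]
This proves \eqref{eq:SmallModuli}, and Theorem \ref{thm:Criterion} gives the first
assertion.

Now suppose that $\F$ is invariant under permutations. Then $\N_\F$ has
$(1-1/b)\#L_k$ elements with $k$ digits, and so $\asymp x^\sigma$ elements below $x$.
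It remains to show that their last digit is equidistributed. As before we work in
$L_k'$, subject to a condition on the positions $\ge k/2$. Let $\pi$ be a transposition
of two digits, and let $J\subseteq[1,k/2)$ consist of $\lfloor k^{1/2}\rfloor$
positions more than $2K$ apart. Let $w^{(j)}$ be obtained from $w$ by applying $\pi$ in
all positions below $j$, and now declare $w$ blocked at $j$ if $w^{(j)}\notin L_k'$.
This happens exactly when $w^{(j)}$ has a forbidden word covering positions $j-1$ and
$j$. By Lemma \ref{lem:Blocked} only $O(\rho^{\#J}\lambda^k)$ words are blocked
throughout $J$. Send every other $w$ to $w^{(j)}$, where $j\in J$ is the least position
at which it is not blocked. By the invariance of $\F$ and the spacing of $J$, the words
$w$ and $w^{(j)}$ are blocked at the same positions. So this map is an involution which
applies $\pi$ to the last digit, and the result follows.
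\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main} assuming Theorem \ref{thm:Forbidden}]
Let $g\in\{2,3,7\}$ be the forbidden exponent. We bound $\lambda$ from below by the
counting argument used by Rosenfeld \cite{Rosenfeld}. Suppose that $\lambda_1>1$ and
$\lambda_1+\lambda_1/(\lambda_1^{g-1}-1)\le b$. If appending a digit to a word of $L_n$
creates a suffix $u^g$, then the new word is determined by $|u|$ and by its prefix of
length $n+1-(g-1)|u|$. By induction on $n$ it follows that
\[
\#L_{n+1}\ge b\#L_n-\sum_{i\ge1}\#L_{n+1-(g-1)i}
\ge\Bigl(b-\sum_{i\ge1}\lambda_1^{1-(g-1)i}\Bigr)\#L_n\ge\lambda_1\#L_n,
\]
and so $\lambda\ge\lambda_1$. For $g=3,7$ we take $\F$ to be the set of all $g$-th
powers. For $g=2$ it suffices to forbid the words $uu$ in which $u$ has no two equal
adjacent digits, and there are $b(b-1)^{i-1}$ of these with $|u|=i$. We choose the
following values.
\[
\begin{array}{c|c|c|c|c|c}
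g&b&\lambda_1&\lambda_0&2\sum|y|\lambda_0^{-|y|}&1-1/\lambda_0\\\hline
2&\ge10&b-1.13&b-1.2&<0.67&>0.88\\
3&\ge5&b-0.25&b-0.3&<0.32&>0.78\\
7&\ge2&b-0.04&b-0.05&<0.28&>0.48
\end{array}
\]
In each row $\lambda_1$ satisfies the inequality above and $\lambda_1>b^{18/19}$. By
monotonicity all these claims need only be checked for the least $b$; for example
$10^{18/19}<8.86$. Thus Theorem \ref{thm:Forbidden} applies. Finally
$\log p=(1+o(1))\log x$ for $x/(\log x)^2<p<x$, and the smaller primes are negligible.
\end{proof}

\section{Decomposition of $\Lambda$ and proof of Theorem
\ref{thm:Criterion}}\label{sec:Decomposition}
From now on, except where a lemma says otherwise, $\A\subseteq[X/b,X)$ is admissible of
length $X$ and its elements are coprime to $b$.

\begin{prop}[Type I estimate]\label{prop:TypeI}
Suppose that \eqref{eq:SmallModuli} holds with $A'$ large enough in terms of $A,b,C$.
Then for every $y$
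\[
\sum_{\substack{d\le X^{2/5}\\(d,b)=1}}
\Bigl|\#\{n\in\A:\,n<y,\,d\mid n\}-\frac{\#\{n\in\A:\,n<y\}}d\Bigr|
\ll\frac{X^\sigma}{\Lg^A}.
\]
\end{prop}

We say that a sequence $\alpha_m$ supported on $m\sim M$ has the \emph{Siegel--Walfisz
property} if, for every $A$, its sum over any arithmetic progression within any
interval is $O_A(M\Lg^{-A})$.

\begin{prop}[Type II estimate]\label{prop:TypeII}
Let $MN\asymp X$ and $X^{1/3}\ll M\le N$. Let $\alpha_m$ and $\beta_n$ be $1$-bounded
sequences, one of which has the Siegel--Walfisz property. Then for every $A$
\[
\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_n\mathbf 1_\A(mn)\ll\frac{X^\sigma}{\Lg^A}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Criterion} assuming Propositions
\ref{prop:TypeI} and \ref{prop:TypeII}]
Let $U=X^{1/3}$. For $n>U$, Vaughan's identity reads
\[
\Lambda(n)=\sum_{\substack{d\mid n\\d\le U}}\mu(d)\log\frac nd
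-\sum_{\substack{dl\mid n\\d,l\le U}}\mu(d)\Lambda(l)
+\sum_{\substack{dl\mid n\\d,l>U}}\mu(d)\Lambda(l).
\]
We sum over $n\in\A$, so that all variables are coprime to $b$. By Proposition
\ref{prop:TypeI}, partial summation and \eqref{eq:PNT}, the first term contributes
$(b/\phi(b))\#\A+O(X^\sigma\Lg^{-A})$. Proposition \ref{prop:TypeI} also applies to the
part of the second term with $dl\le X^{2/5}$. Its main term is negligible by
\eqref{eq:PNT}, because for each $l$ the sum over $d$ has length at least $X^{1/15}$.

In the rest of the second term we put $m=dl$, and in the third term we put $m=d$. In
both cases we obtain a bilinear sum in $m$ and $n/m$, with coefficients bounded by
$\Lg$ and with both variables $\gg X^{1/3}$. We split it into dyadic ranges. The
coefficient of $m$ has the Siegel--Walfisz property by \eqref{eq:SW}; in the first case
we apply \eqref{eq:SW} for each fixed $l$, noting that $d>X^{1/15}$. Proposition
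\ref{prop:TypeII} shows that these sums are negligible.
\end{proof}

\section{Type I estimate}\label{sec:TypeI}
The large sieve approach below follows Dartyge and Mauduit \cite{DM} and Maynard
\cite[\S8]{Maynard1}. We state the required bound in the generality needed later.

\begin{lem}[Sums over fractions]\label{lem:Fractions}
Let $\A$ be any admissible set of length $Y$. Let $D\ge1$, $d_2\mid b^\infty$ and
$Z=D^2d_2$. Then, uniformly in $\nu\in\mathbb R$,
\[
\sum_{d_1\sim D}\ \ssum_{a\bmod d_1d_2}\Bigl|F_\A\Bigl(\frac a{d_1d_2}+\nu\Bigr)\Bigr|
\la d_2^{1/2}\bigl(Z^\kappa+ZY^{-\sigma/2}\bigr).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:TypeI} assuming Lemma \ref{lem:Fractions}]
We detect $d\mid n$ by additive characters and reduce the fractions. The sum in question
is then
\[
\ll X^\sigma\Lg\sum_{1<d_1\le X^{2/5}}\frac1{d_1}\ \ssum_{a\bmod d_1}
\Bigl|F_{\A\cap[0,y)}\Bigl(\frac a{d_1}\Bigr)\Bigr|.
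\]
By Lemma \ref{lem:Fractions} the terms with $d_1\sim D$ contribute
$\la X^\sigma(D^{2\kappa-1}+DX^{-\sigma/2})$. Since $\sigma/2>2/5$, this suffices once
$D$ exceeds a suitable power of $\Lg$. For smaller $D$ we use \eqref{eq:SmallModuli}.
\end{proof}

\section{Type II estimate}\label{sec:TypeII}
In proving Proposition \ref{prop:TypeII} we may assume that $\alpha$ and $\beta$ are
supported on integers coprime to $b$. Let $q$ be the least power of $b$ with
$q\ge2NM^{1/6}$, and put
\[
R=\frac q{2N}\asymp M^{1/6},\qquad T=\frac Xq\asymp M^{5/6},\qquad E=M^{1/4},\qquad
H=M^{1/15}.
\]
Since $M^2\ll X\ll M^3$, we have
\begin{equation}\label{eq:qRange}
M^{7/6}\ll q\ll M^{13/6}.
\end{equation}
Let $\D$ be the set of $d=d_1d_2$ with $d_1\le H$ and $d_2\le E$, and for such $d$ put
$Y_d=X^{-\epsilon}d_1q/H$. Fix an even smooth function $\psi:\mathbb R\to[0,1]$ which
equals $1$ on $[-1,1]$ and is supported on $[-2,2]$. Our major arcs are described by the
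$1$-periodic function
\[
\omega(\xi)=\sum_{d\in\D}\ \sum_{a\in\Z,\ (a,d)=1}\psi\bigl(Y_d(\xi-a/d)\bigr).
\]
The fractions here are at least $M^{-19/30}$ apart, while
$1/Y_d\ll X^\epsilon M^{-11/10}$. So the terms have disjoint supports, and
$0\le\omega\le1$. The function $\omega$ is the Fourier transform of
\begin{equation}\label{eq:Kernel}
\Psi(z)=\sum_{d\in\D}\ \ssum_{a\bmod d}e\Bigl(\frac{az}d\Bigr)
\frac1{Y_d}\hat\psi\Bigl(\frac z{Y_d}\Bigr),\qquad z\in\Z.
\end{equation}
We put $f^\sharp=\mathbf 1_\A*\Psi$ and $f^\flat=\mathbf 1_\A-f^\sharp$. Proposition
\ref{prop:TypeII} is the sum of the following two estimates.

\begin{prop}[Major arcs]\label{prop:Major}
For every $A$ we have
$\sum_{m,n}\alpha_m\beta_nf^\sharp(mn)\ll X^\sigma\Lg^{-A}$.
\end{prop}

\begin{prop}[Minor arcs]\label{prop:Minor}
We have $\sum_{m,n}\alpha_m\beta_nf^\flat(mn)\ll X^{\sigma-\epsilon}$.
\end{prop}

\section{Fourier estimates}\label{sec:Fourier}
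Up to and including Lemma \ref{lem:Hybrid}, $\A$ is any admissible set of length $Y$.

\begin{lem}[$\ell^2$ bound]\label{lem:L2}
Let $Z\ge1$, and let the points $\theta_i$ be $Z^{-1}$-spaced modulo $1$. Then
$\sum_i|F_\A(\theta_i)|^2\la Z^\kappa+ZY^{-\sigma}$.
\end{lem}
\begin{proof}
Split $\A$ at the largest power $B$ of $b$ with $B\le\min(Z,Y)$, and bound $F_{\A''}$
trivially. The large sieve gives $\sum_i|F_{\A'}(\theta_i)|^2\la ZB^{-\sigma}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Fractions}]
Split $\A$ at some $B\asymp Y^{1/2}$, and apply Cauchy--Schwarz to the sum of
$|F_{\A'}(\theta)F_{\A''}(B\theta)|$ over the points $\theta=a/d_1d_2+\nu$. These points
are $(4Z)^{-1}$-spaced. So are the distinct values of $B\theta$ modulo $1$, and each of
them occurs at most $d_2$ times since $(d_1,B)=1$. Now apply Lemma \ref{lem:L2} to both
factors.
\end{proof}

The next proof uses the lowest digits to sum over the centres and the highest digits to
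sum over the displacements, as in the hybrid bounds of \cite[\S10]{Maynard1}.

\begin{lem}[Hybrid bound]\label{lem:Hybrid}
Let $Z,\Delta\ge1$, and let the points $\theta_i$ be $Z^{-1}$-spaced modulo $1$. Then
\[
\sum_i\ \sum_{h\in\Z,\ |h-Y\theta_i|\le\Delta}|F_\A(h/Y)|^2
\la(Z\Delta)^\kappa+Z\Delta Y^{-\sigma}.
\]
\end{lem}
\begin{proof}
If $4Z\Delta>Y$, then each residue class $h\bmod Y$ occurs $O(Z\Delta/Y)$ times, and we
use \eqref{eq:Parseval}. Otherwise let $B_1\le Z$ and $B_2\le\Delta$ be the largest such
powers of $b$. Splitting at $B_1$ and at $Y/B_2$ bounds $|F_\A(h/Y)|^2$, up to a power of
$\Lg$, by $\la1$ terms $|F_{\A_1}(h/Y)F_{\A_2}(h/B_2)|^2$, where $\A_j$ has length $B_j$.
For each $i$, the sum of $|F_{\A_2}(h/B_2)|^2$ over $h$ is $\la\Delta^\kappa$ by
\eqref{eq:Parseval}. The points $h/Y$ maximizing the first factor, one for each $i$, are
$(2Z)^{-1}$-spaced. Lemma \ref{lem:L2} completes the proof.
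\end{proof}

We now return to our set $\A\subseteq[X/b,X)$. For $|z|\le X^{1-\epsilon}$ and a
Dirichlet character $\chi$, put
\[
J_\chi(\theta,t,z)=\sum_{y\in\A}\overline\chi(y)e(-\theta y)(y+z)^{-it},
\]
and write $J$ for the same sum without the character. Both of the next two lemmas view a
set of digit strings as a sumset, a device applied to character sums in \cite{BCS}.

\begin{lem}[Twists by $n^{it}$]\label{lem:Mellin}
Let $D,T_1\ge1$ and $Z=D^2d_2$, and suppose that $Z^2T_1^{5/4}\le X^{1-\epsilon}$. Then
\[
\sum_{d_1\sim D}\ \ssum_{a\bmod d_1d_2}\
\sup_{\substack{1+|t|\sim T_1\\|z|\le X^{1-\epsilon}}}
\Bigl|J\Bigl(\frac a{d_1d_2},t,z\Bigr)\Bigr|
\la X^\sigma d_2^{1/2}Z^\kappa T_1^{\kappa/2-1/4}.
\]
\end{lem}
\begin{proof}
Split $\A$ at the least power $Y\ge Z^2$ of $b$. A piece $\A'+Y\A''$ contributes
$\sum_{u\in\A'}e(-\theta u)h(u)$ to $J(\theta,t,z)$, where
\[
h(u)=\sum_{c\in\A''}e(-\theta Yc)(u+Yc+z)^{-it}.
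\]
We first show that
\begin{equation}\label{eq:h0}
h(0)\la(X/Y)^\sigma T_1^{\kappa/2-1/4}.
\end{equation}
We may assume that $T_1$ is large. Let $B$ be a power of $b$ with $B^2\asymp T_1$ and
$B^2/T_1$ sufficiently large; then $B^2\le X/Y$. Splitting $\A''$ twice, we write
$Yc=(X/B^2)(vB+w)+c'$. Here $v\ge B/b$ and $w$ run over admissible sets of length $B$,
and $c'<X/B^2$ takes $\la(X/YB^2)^\sigma$ values. Fix $c'$. Then
$Yc+z=(X/B^2)(vB+w+z')$ with $|z'|\le1+B^2X^{-\epsilon}$, so $vB+w+z'\asymp B^2$. By
Cauchy--Schwarz, the square of the sum over $v$ and $w$ is
\[
\la B^\sigma\sum_{v,v'}\Bigl|\sum_{0\le w<B}
\Bigl(\frac{vB+w+z'}{v'B+w+z'}\Bigr)^{it}\Bigr|.
\]
For $v\ne v'$ the phase has a monotonic derivative, of size
$\asymp|t||v-v'|/B^3\asymp|v-v'|/B$ and at most $1/2$. By the Kusmin--Landau inequality
the inner sum is $O(B/|v-v'|)$. The displayed expression is therefore
$\la B^{2\sigma+1}$. Hence the sum over $v$ and $w$ is $\la B^{2\sigma}B^{\kappa-1/2}$,
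and \eqref{eq:h0} follows.

Next, for $|u|\le2Y$ and $j=0,1,2$, the $j$-th derivative of $h(u)-h(0)$ is trivially
$\la(X/Y)^\sigma(YT_1/X)Y^{-j}$, and by hypothesis $YT_1/X\le T_1^{-1/4}$. Multiplying by
a smooth cutoff and expanding in a Fourier series of period $4Y$, we find that on $[0,Y]$
\[
h(u)=\sum_{j\in\Z}c_je\Bigl(\frac{ju}{4Y}\Bigr),\qquad
c_j\la\frac{(X/Y)^\sigma T_1^{\kappa/2-1/4}}{1+j^2},
\]
uniformly in $\theta,t,z$. The result follows from Lemma \ref{lem:Fractions} applied to
$\A'$ with $\nu=-j/4Y$, since $ZY^{-\sigma/2}\le Z^\kappa$.
\end{proof}

\begin{lem}[Twists by characters]\label{lem:Character}
Let $\chi$ be a primitive character modulo $d\mid b^\infty$, and suppose that
$d^3(1+|t|)\le X$. Then $J_\chi(\theta,t,z)\la X^\sigma d^{\kappa/2-1/4}$.
\end{lem}
\begin{proof}
We may assume that $d>1$. Let $B$ and $Q$ be as in Lemma \ref{lem:Cut}. We claim that for
$(uu',b)=1$
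\begin{equation}\label{eq:Complete}
\sum_{v\bmod Q}\chi(u+Bv)\overline\chi(u'+Bv)=0\qquad\text{unless }u\equiv u'\pmod Q.
\end{equation}
The sum factors over the primes. Let $p^i\parallel d$ and $p^j\parallel B$ with
$1\le j<i$. As $v$ varies, the ratio $1+(u-u')(u'+Bv)^{-1}$ modulo $p^i$ uniformly covers
a coset of the group of units congruent to $1$ modulo $((u-u')p^j,p^i)$. Since $\chi$ is
primitive, the factor at $p$ vanishes unless $p^{i-j}\mid u-u'$. This proves
\eqref{eq:Complete}.

Split $\A$ twice, writing $y=u+Bv+B^2w$ with $u$ and $v$ in admissible sets of length $B$.
Replacing $(y+z)^{-it}$ by $(B^2w+z)^{-it}$ changes each term by $O(1/d)$. For fixed $w$
we apply Cauchy--Schwarz in $v$, and extend $v$ to $O(1)$ complete periods modulo $Q$.
Since $Q\asymp B$, \eqref{eq:Complete} shows that the square of the sum over $u$ and $v$
is $\la B^{2\sigma+1}$. Hence $J_\chi\la X^\sigma(B^{\kappa-1/2}+1/d)$, and
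$B\ge d^{1/2}$.
\end{proof}

\section{Major arcs}\label{sec:Major}
\begin{proof}[Proof of Proposition \ref{prop:Major}]
Put $\psi_d(z)=Y_d^{-1}\hat\psi(z/Y_d)\psi(z/q)$. As $Y_d\le qX^{-\epsilon}$, inserting the
factor $\psi(z/q)$ in \eqref{eq:Kernel} changes our sum by $O(1)$. It then becomes
\[
\sum_{d\in\D}\ \ssum_{a\bmod d}\ \sum_{m,n}\alpha_m\beta_n
e\Bigl(\frac{amn}d\Bigr)V_{a/d}(mn),\qquad
V_{\theta}(x)=\sum_{y\in\A}e(-\theta y)\psi_d(x-y).
\]
The function $V_\theta$ is supported on $x\asymp X$, and its $j$-th derivative is
$O_j(Y_d^{-j})$. By Mellin inversion
\[
V_\theta(x)=\frac1{2\pi}\int\tilde V_\theta(t)x^{-1+it}\,dt,\qquad
\tilde V_\theta(t)=\int V_\theta(x)x^{-it}\,dx=\int\psi_d(z)J(\theta,t,z)\,dz.
\]
Repeated integration by parts lets us discard $|t|>X^{1+\epsilon}/Y_d$. We fix $d_2$, and
restrict to dyadic ranges $d_1\sim D$ and $1+|t|\sim T_1$. There are $\la1$ choices, and
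\begin{equation}\label{eq:Ranges}
D\le M^{1/15},\qquad d_2\le M^{1/4},\qquad T_1\ll X^{2\epsilon}M^{9/10}/D.
\end{equation}
Since $\int|\psi_d|\ll1$, it suffices to bound
\[
\Sigma=\sum_{d_1\sim D}\ \sup_{|z|\le2q}\ \int_{1+|t|\sim T_1}
\Bigl|\ssum_{a\bmod d}J\Bigl(\frac ad,t,z\Bigr)P\Bigl(\frac ad,t\Bigr)\Bigr|\,dt,
\]
where $d=d_1d_2$ and $P(\theta,t)=\sum_{m,n}\alpha_m\beta_ne(\theta mn)(mn)^{-1+it}$. The
hypotheses of Lemmas \ref{lem:Mellin} and \ref{lem:Character} follow from
\eqref{eq:Ranges}, since $(D^2d_2)^2T_1^{5/4}$ and $d_2^3T_1$ are both $O(M^{1.9})$. We
give two bounds for $\Sigma$.

For the first, we separate $m$ and $n$ into residue classes modulo $d$. The matrix
$(e(auv/d))_{u,v\bmod d}$ has norm $d^{1/2}$, so Cauchy--Schwarz and \eqref{eq:MeanValue}
give
\[
\int_{|t|\le2T_1}\Bigl|P\Bigl(\frac ad,t\Bigr)\Bigr|dt
\ll d^{1/2}\Bigl(\frac{T_1}M+\frac1d\Bigr)^{1/2}\Bigl(\frac{T_1}N+\frac1d\Bigr)^{1/2}
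\le d^{-1/2}\Bigl(1+\frac{dT_1}M\Bigr).
\]
Together with Lemma \ref{lem:Mellin}, this yields
\begin{equation}\label{eq:Major1}
\Sigma\la X^\sigma D^{2\kappa-1/2}d_2^{\kappa}T_1^{\kappa/2-1/4}
\Bigl(1+\frac{Dd_2T_1}M\Bigr).
\end{equation}

For the second, we write $a/d\equiv a_1/d_1+a_2/d_2\pmod 1$. For $(xy,b)=1$ we have
\[
\ssum_{a_2\bmod d_2}e\Bigl(\frac{a_2(x-y)}{d_2}\Bigr)
=\sum_{\chi\bmod d_2}\frac{|\tau(\chi)|^2}{\phi(d_2)}\chi(x)\overline\chi(y),
\]
where $\tau(\chi)$ is the Gauss sum. The coefficients here are $O(1)$. They vanish unless
the conductor of $\chi$ is $d_2$ divided by a square-free number, and hence at least
$d_2/b$. By Lemma \ref{lem:Character}, the sum over $a_2$ in $\Sigma$ is therefore
\[
\la X^\sigma d_2^{\kappa/2-1/4}\sum_{\chi\bmod d_2}|P_\chi(a_1/d_1,t)|,
\]
where $P_\chi$ is $P$ with the extra factor $\chi(mn)$. We separate $m$ and $n$ into
residue classes modulo $d_1$ and argue as before, using the orthogonality of characters
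and then \eqref{eq:MeanValue} modulo $d$. The integral of the last sum over $\chi$ is then
$\ll d_1^{1/2}d_2(T_1/M+1/d)=d_1^{-1/2}(1+dT_1/M)$. Summing trivially over $a_1$ and
$d_1$, we obtain
\begin{equation}\label{eq:Major2}
\Sigma\la X^\sigma D^{3/2}d_2^{\kappa/2-1/4}\Bigl(1+\frac{Dd_2T_1}M\Bigr).
\end{equation}

Apart from the factor $X^\sigma$, both bounds are largest when $\kappa=1/19$. If
$Dd_2T_1>M$, then \eqref{eq:Major1} and \eqref{eq:Ranges} give
\[
\Sigma\la X^\sigma D^{23/38}d_2^{20/19}T_1^{59/76}M^{-1}
\ll X^{\sigma+2\epsilon}M^{-29/760},
\]
which is acceptable. If $Dd_2T_1\le M$, we take the geometric mean of \eqref{eq:Major1}
and \eqref{eq:Major2} with weights $4/5$ and $1/5$. This gives
\[
\Sigma\la X^\sigma D^{-3/190}d_2^{-1/380}T_1^{-17/95},
\]
which is acceptable unless $Dd_2T_1$ is at most a fixed power of $\Lg$. In that case the
Siegel--Walfisz property and partial summation show that $P(a/d,t)$ is smaller than any
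power of $1/\Lg$, and the trivial bound $J\la X^\sigma$ suffices.
\end{proof}

\section{Minor arcs}\label{sec:Minor}
Let $\U$ be an admissible set of length $q$, and write $F=F_\U$ and
$F^\flat=(1-\omega)F$. Define
\[
\mathcal C(m,r,\ell)=
\sum_{\substack{h_1,h_2\bmod q\\h_1(m+r)-h_2m\equiv\ell\ (\mathrm{mod}\ q)}}
F^\flat\Bigl(\frac{h_1}q\Bigr)\overline{F^\flat\Bigl(\frac{h_2}q\Bigr)}.
\]
A dash will restrict a sum to those $m\sim M$ with $(m(m+r),b)=1$.

\begin{prop}[Correlation estimate]\label{prop:Correlation}
We have
\[
\Omega:=\frac1{MR}\sum_{1\le r\le R}\ \sum_{|\ell|\le R}\ \psum_m|\mathcal C(m,r,\ell)|
\ll M^{-1/22}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:Minor} assuming Proposition
\ref{prop:Correlation}]
We split $\A$ at $q$, and then fix the top digit of the lower part. By linearity we may
thus assume that $\A=\U+q\V$, where $\U$ and $\V$ are admissible of lengths $q$ and $T$,
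and $\U$ lies in an interval of length $q/b$. Let $[x_0,x_0+q)$ be the concentric interval
of length $q$. Since $Y_d\le qX^{-\epsilon}$, the function
$u=\mathbf 1_\U-\mathbf 1_\U*\Psi$ has $\ell^1$ norm $O(X^{-10})$ outside this interval.
Hence
\[
f^\flat(x)=\sum_{c\in\V}u(x-cq)
=\mathbf 1_\V\Bigl(\Bigl\lfloor\frac{x-x_0}q\Bigr\rfloor\Bigr)G(x)+O(X^{-10}),
\]
where
\[
G(x)=\sum_{c\in\Z}u(x-cq)
=q^{-\kappa}\sum_{h\bmod q}F^\flat\Bigl(\frac hq\Bigr)e\Bigl(\frac{hx}q\Bigr).
\]

Partition $[M,2M)$ into $O(M/R)$ intervals $I$ of length at most $R$. For given $n$ and
$I$, the product $mn$ varies by less than $q$. So the $m\in I$ with
$\lfloor(mn-x_0)/q\rfloor\in\V$ form an interval $I_n$. For given $I$, each element of
$\V$ is reached by $O(q/M)$ values of $n$. Thus $I_n$ is non-empty for
$\ll N\#\V\la NT^\sigma$ pairs $(n,I)$. For any complex numbers $z_m$ we have
\[
\Bigl|\sum_{m\in I_n}z_m\Bigr|\ll\int_0^1\min\bigl(R,\|\gamma\|^{-1}\bigr)
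\Bigl|\sum_{m\in I}z_me(\gamma m)\Bigr|d\gamma.
\]
So at the cost of a factor $O(\Lg)$ we may replace $I_n$ by $I$ for these pairs, after
multiplying $\alpha_m$ by $e(\gamma m)$ for a single $\gamma$.

Fix a Schwartz function $W\ge0$ with $W\ge1$ on $[1/2,1]$, with $W(0)=0$, and with $\hat W$
supported on $[-1,1]$. By Cauchy--Schwarz, the sum $S$ in Proposition \ref{prop:Minor}
satisfies
\[
|S|^2\la1+NT^\sigma\sum_I\sum_{n\in\Z}W\Bigl(\frac n{2N}\Bigr)
\Bigl|\sum_{m\in I}\alpha_mG(mn)\Bigr|^2.
\]
We expand the square. By the divisor bound and Parseval's identity, the diagonal terms of
the double sum give
\[
\ll\sum_{x\ne0}|x|^{\epsilon}\Bigl(1+\frac{|x|}X\Bigr)^{-2}|G(x)|^2
\ll X^\epsilon T\sum_{x\bmod q}|G(x)|^2\la X^\epsilon Tq^\sigma.
\]
The other terms come from pairs $m,m+r$ with $1\le r\le R$. Poisson summation gives
\[
\sum_nW\Bigl(\frac n{2N}\Bigr)G((m+r)n)\overline{G(mn)}
=2Nq^{-2\kappa}\sum_{|\ell|\le R}\hat W\Bigl(\frac{-\ell}R\Bigr)\mathcal C(m,r,\ell).
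\]
Since $NR\asymp q$ and $MN\asymp qT=X$, we conclude that
\[
|S|^2\la X^{2\sigma}\Bigl(\frac{X^{\kappa+\epsilon}}R+T^\kappa\Omega\Bigr)
\ll X^{2\sigma}\bigl(X^\epsilon M^{3/19-1/6}+M^{5/114-1/22}\bigr).
\]
Both exponents of $M$ are negative, so the result follows.
\end{proof}

\section{Correlation estimates}\label{sec:Correlation}
We begin with the source of cancellation. Let $d\mid b^\infty$, and let $j_1,j_2$ be units
modulo $d$. If $(m,b)=1$ and $j_1(m+r)\equiv j_2m\pmod d$, then $(j_2-j_1,d)=(r,d)$, and
$m$ is determined modulo $d/(r,d)$. Hence
\begin{equation}\label{eq:Countm}
\frac1M\#\{m\sim M:\,(m,b)=1,\ j_1(m+r)\equiv j_2m\ (\mathrm{mod}\ d)\}
\ll\frac1M+\frac{(r,d)}d.
\end{equation}

\begin{lem}[Correlation with a dilate]\label{lem:Dilate}
Let $d\mid b^\infty$ with $1<d\le X$, and let $B$ and $Q$ be as in Lemma \ref{lem:Cut}. Let
$\theta\in\mathbb R$. For $i=1,2$ put $g_i(j)=F_{\U_i}(\theta+j/d)\Gamma_i(j)$, where $\U_i$
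is admissible of length $B$ and $\Gamma_i$ is a function on $\Z/Q\Z$. Then for $1\le r\le R$
\[
\frac1M\psum_m\Bigl|\ssum_{j\bmod d}g_1(mj)\overline{g_2((m+r)j)}\Bigr|
\la X^\epsilon(r,d)^{1/2}B^{(3\kappa-1)/2}\Bigl(1+\frac BM\Bigr)
\|\Gamma_1\|_2\|\Gamma_2\|_2,
\]
where $\|\Gamma\|_2^2=\sum_{j\bmod Q}|\Gamma(j)|^2$.
\end{lem}
\begin{proof}
Fix $m$, and put $\Phi(j)=\mathbf 1_{(j,d)=1}\Gamma_1(mj)\overline{\Gamma_2((m+r)j)}$ and
$\hat\Phi(z)=\sum_{j\bmod d}\Phi(j)e(-jz/d)$. Expanding $F_{\U_1}$ and $F_{\U_2}$ shows that
the inner sum $S_m$ satisfies
\[
|S_m|\le B^{-2\sigma}\sum_{u_1\in\U_1}\sum_{u_2\in\U_2}|\hat\Phi(mu_1-(m+r)u_2)|.
\]
The function $\Phi$ has a period $Q'\mid d$ with $Q'\le bQ$, so $\hat\Phi$ is supported on
multiples of $d/Q'$. As $d\le B^2$, each $u_1$ leaves $O(B^2/d)$ values of $u_2$ giving a
non-zero term. Moreover each residue $z\bmod d$ comes from at most
\[
\nu(m)=\#\{(y_1,y_2):\,|y_1|,|y_2|<B,\ m(y_1-y_2)\equiv ry_2\ (\mathrm{mod}\ d)\}
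\]
pairs $(u_1,u_2)$. By Parseval's identity
\[
\sum_{z\bmod d}|\hat\Phi(z)|^2\le\frac{d^2}Q\Theta(m),\qquad
\Theta(m)=\ssum_{j\bmod Q}|\Gamma_1(mj)\Gamma_2((m+r)j)|^2.
\]
Cauchy--Schwarz therefore gives
\begin{equation}\label{eq:Sm}
|S_m|^2\la B^{-4\sigma}\cdot\frac{B^{\sigma+2}}d\cdot\nu(m)\frac{d^2}Q\Theta(m)
\ll B^{3\kappa}\cdot\frac{d\,\nu(m)}{B^2}\cdot\Theta(m).
\end{equation}

We now average the last two factors over $m$. The pairs with $y_1=y_2$ contribute
$O(1+B(r,d)/d)$ to $\nu(m)$. For the other pairs we fix $y_2$. Then $m(y_1-y_2)$ is a
non-zero integer of size $O(MB)$ in a given class modulo $d$, and the divisor bound leaves
$O(X^\epsilon(1+MB/d))$ choices of $m$ and $y_1$. Using $d\le B^2$ again, we get
\[
\frac1M\psum_m\frac{d\,\nu(m)}{B^2}\ll X^\epsilon\Bigl(1+\frac BM+\frac{(r,d)}B\Bigr).
\]
In $\Theta(m)$, the arguments $j_1=mj$ and $j_2=(m+r)j$ are units satisfying
$j_1(m+r)\equiv j_2m\pmod Q$. So by \eqref{eq:Countm}
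\[
\frac1M\psum_m\Theta(m)\ll\Bigl(\frac1M+\frac{(r,Q)}B\Bigr)\|\Gamma_1\|_2^2\|\Gamma_2\|_2^2.
\]
Since $(r,Q)\le\min((r,d),B)$, the product of the two expressions in parentheses is
$\ll(r,d)(1+B/M)^2/B$. The lemma follows from \eqref{eq:Sm} and Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Correlation}]
We first locate the fixed point. Write $\ell/r=\ell_0/r_0$ in lowest terms, and $r_0=r_1r_2$
with $(r_1,b)=1$ and $r_2\mid b^\infty$. Choose $a_1$ with
$a_1r_2q\equiv-\ell_0\pmod{r_1}$, so that $(a_1,r_1)=1$, and put
\[
\theta=\theta(\ell/r)=\frac{a_1}{r_1}+\frac{\ell}{rq}.
\]
Then $r_2q\theta\in\Z$ and $r\theta\equiv\ell/q\pmod1$. The congruence defining
$\mathcal C(m,r,\ell)$ is therefore equivalent to
\[
(m+r)\Bigl(\frac{h_1}q-\theta\Bigr)\equiv m\Bigl(\frac{h_2}q-\theta\Bigr)\pmod1.
\]
Since $m$ and $m+r$ are coprime to $b$, the two numbers $h_i/q-\theta$ have the same
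denominator $d\mid r_2q$. For the transform of a set of length $Y$, and for $F^\flat$ with
$Y=q$, let a tilde denote multiplication by the indicator function of $Y^{-1}\Z$. Then
\[
\mathcal C(m,r,\ell)=\sum_{d\mid r_2q}\mathcal C_d,\qquad
\mathcal C_d=\ssum_{j\bmod d}\tilde F^\flat\Bigl(\theta+\frac{mj}d\Bigr)
\overline{\tilde F^\flat\Bigl(\theta+\frac{(m+r)j}d\Bigr)}.
\]

We fix $d$ and $r_2$, and restrict $\ell/r$ to the family $\mathcal R$ of fractions with
this value of $r_2$, with $r_1\sim D$, and with $\max(r_0,|\ell_0|)\sim V$. There are $\la1$
such choices, and we may assume that $Dr_2\le2V\le2R$. Each fraction in $\mathcal R$ comes
from pairs $(r,\ell)=(vr_0,v\ell_0)$ with $v\le R/V$.

We will twice use the following bound. Let $B\le q$ be a power of $b$, let $Q=d/(d,B)$, and
let $\U''$ be admissible of length $q/B$. Then
\begin{equation}\label{eq:Mass}
\sum_{\ell/r\in\mathcal R}\ \sum_{j\bmod Q}
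\Bigl|\tilde F_{\U''}\Bigl(B\theta+\frac{Bj}d\Bigr)\Bigr|^2
\la(QV^2)^\kappa+\frac{QDV}{r_2}\Bigl(\frac Bq\Bigr)^\sigma.
\end{equation}
Indeed, each argument is the sum of a centre $B(a_1/r_1+j/d)$ and a displacement
$(\ell/r)(B/q)$. The distinct centres are $(4D^2Q)^{-1}$-spaced modulo $1$, and
$|\ell/r|\le2V/Dr_2$. The displacement determines $\ell/r$, and the centre then determines
$j\bmod Q$. So \eqref{eq:Mass} follows from Lemma \ref{lem:Hybrid} with $Z=4D^2Q$ and
$\Delta=2V/Dr_2$.

\emph{Small $d$.} Suppose that $d\le E$. By Cauchy--Schwarz,
$|\mathcal C_d|\le\sum^*_j|\tilde F^\flat(\theta+j/d)|^2$. If $2V\le H$, then $a_1/r_1+j/d$
has denominator $r_1d\in\D$, and $|\ell/rq|\le H/r_1q\le1/Y_{r_1d}$. Hence
$\omega(\theta+j/d)=1$ and $\mathcal C_d=0$. If $2V>H$, then by \eqref{eq:Mass} with $B=1$
the contribution to $\Omega$ is
\begin{equation}\label{eq:Small}
\la\frac1V\bigl((EV^2)^\kappa+EDVq^{-\sigma}\bigr)\ll E^\kappa H^{2\kappa-1}+ERq^{-\sigma}.
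\end{equation}

\emph{Large $d$, without the cutoff.} Suppose now that $d>E$. Let $\mathcal C_d^0$ be
defined like $\mathcal C_d$, but with $F$ in place of $F^\flat$. Let $B=B(d)$. By Lemma
\ref{lem:Cut} we have $B\le q$ and
\begin{equation}\label{eq:BRange}
E^{1/2}\le B\ll(r_2q)^{1/2}.
\end{equation}
Splitting $\U$ at $B$ expresses $\tilde F(\theta+j/d)$ as a sum of $\la1$ terms
$F_{\U'}(\theta+j/d)\Gamma(j)$, where $\Gamma(j)=\tilde F_{\U''}(B\theta+Bj/d)$ has period
$Q$. We apply Lemma \ref{lem:Dilate} to each pair of terms. We sum over $v$ by means of
\begin{equation}\label{eq:Gcd}
\sum_{v\le y}(v,d)^{1/2}\le y\sum_{l\mid d}l^{-1/2}\ll y,
\end{equation}
and over $\mathcal R$ by means of \eqref{eq:Mass}. As $r_2\ll V$ and $D\ll R/r_2$, the
contribution of $\mathcal C_d^0$ to $\Omega$ is
\begin{align*}
&\la X^\epsilon\frac{r_2^{1/2}}VB^{(3\kappa-1)/2}\Bigl(1+\frac BM\Bigr)
\Bigl((BV^2)^\kappa+\frac{BDV}{r_2}\Bigl(\frac Bq\Bigr)^\sigma\Bigr)\\
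&\ll X^\epsilon\Bigl(1+\frac BM\Bigr)
\Bigl(B^{(5\kappa-1)/2}+\frac{RB^{(3+\kappa)/2}}{r_2^{3/2}q^\sigma}\Bigr).
\end{align*}
By \eqref{eq:BRange} and $r_2\le R$, this is
\begin{equation}\label{eq:Large}
\ll X^\epsilon\Bigl(E^{(5\kappa-1)/4}+Rq^{(5\kappa-1)/4}+\frac{Rq^{(5\kappa+1)/4}}M\Bigr).
\end{equation}

\emph{Large $d$, restoring the cutoff.} Let $\mathcal M$ be the set of $h\bmod q$ with
$\omega(h/q)\ne0$. Then $|\mathcal C_d-\mathcal C_d^0|$ is at most the sum of
$|F(h_1/q)F(h_2/q)|$ over those terms of $\mathcal C_d$ in which $h_1$ or $h_2$ lies in
$\mathcal M$.

Such terms exist only if $d$ is very large. Indeed, suppose that $\theta+j/d$ lies within
$2/Y_{d'}$ of a fraction with denominator $d'=d_1'd_2'\in\D$. That fraction differs from
$a_1/r_1+j/d$, because $d>E\ge d_2'$. Hence
\[
\frac1{r_1dd_1'E}\le\frac R{r_1q}+\frac{2X^\epsilon H}{d_1'q},
\qquad\text{and so}\qquad\frac1d\ll\frac{X^\epsilon EH}N.
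\]

Next, we have $\#\mathcal M\la X^\epsilon EH^2$. Consider the arcs with given $d_2'$ and with
$d_1'\sim D'$. Lemma \ref{lem:Hybrid} applies to them with $Z=4D'^2d_2'$ and
$\Delta=2X^\epsilon H/D'$, so that $Z\Delta\ll X^\epsilon EH^2\le q$. Thus
$\sum_{h\in\mathcal M}|F(h/q)|^2\la(X^\epsilon EH^2)^\kappa$, and by Cauchy--Schwarz
\begin{equation}\label{eq:ArcSum}
\sum_{h\in\mathcal M}|F(h/q)|\la X^\epsilon(EH^2)^{(1+\kappa)/2}.
\end{equation}

Now fix $r$ and $h_1\in\mathcal M$; the terms with $h_2\in\mathcal M$ are treated in the same
way. If $h_1/q-\theta$ has denominator $d$, then $q\mid d(h_1r-\ell)$. This leaves
$O(1+R(q,d)/q)$ values of $\ell$. For each of them $h_2$ is determined by $m$, and by
\eqref{eq:Countm}, \eqref{eq:Parseval} and Cauchy--Schwarz
\[
\frac1M\psum_m\Bigl|F\Bigl(\frac{h_2}q\Bigr)\Bigr|
\la q^{\kappa/2}\Bigl(\frac1M+\frac{(r,d)}d\Bigr)^{1/2}.
\]
We average over $r$ using \eqref{eq:Gcd}, and sum over $h_1$ using \eqref{eq:ArcSum}. Since
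$(q,d)\le(qd)^{1/2}$ and $q\ge M$, we have
$(1+R(q,d)/q)(M^{-1/2}+d^{-1/2})\ll RM^{-1/2}+d^{-1/2}$. So the contribution of
$\mathcal C_d-\mathcal C_d^0$ to $\Omega$ is
\begin{equation}\label{eq:Cross}
\la X^{2\epsilon}(EH^2)^{(1+\kappa)/2}q^{\kappa/2}
\Bigl(\frac R{M^{1/2}}+\Bigl(\frac{EH}N\Bigr)^{1/2}\Bigr).
\end{equation}

\emph{Conclusion.} Each of the seven terms in \eqref{eq:Small}, \eqref{eq:Large} and
\eqref{eq:Cross} increases with $\kappa$, so we may put $\kappa=1/19$. We use
\eqref{eq:qRange} and $N\asymp qM^{-1/6}$. Apart from the factors $X^\epsilon$ and
$X^{2\epsilon}$, the terms are then, in order,
\[
\ll M^{-53/1140},\quad M^{-157/228},\quad M^{-7/152},\quad M^{-11/228},\quad
M^{-17/114},\quad M^{-17/228},\quad M^{-83/760}.
\]
The largest of these is $M^{-7/152}$. Since $7/152>1/22$, we obtain $\Omega\ll M^{-1/22}$
when $\epsilon$ is small enough.
\end{proof}

This completes the proof of Proposition \ref{prop:TypeII}, and with it the proofs of
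Theorems \ref{thm:Main}, \ref{thm:Forbidden} and \ref{thm:Criterion}.

\begin{thebibliography}{99}
\bibitem{BCS} W. D. Banks, A. Conflitti and I. E. Shparlinski, \emph{Character sums over
integers with restricted $g$-ary digits}, Illinois J. Math. 46 (2002), 819--836.
\bibitem{Bourgain} J. Bourgain, \emph{Prescribing the binary digits of primes, II}, Israel J.
Math. 206 (2015), 165--182.
\bibitem{BR} V. Bui and M. Rosenfeld, \emph{An explicit condition for boundedly
supermultiplicative subshifts}, arXiv:2410.19654.
\bibitem{DM} C. Dartyge and C. Mauduit, \emph{Nombres presque premiers dont l'\'ecriture en
base $r$ ne comporte pas certains chiffres}, J. Number Theory 81 (2000), 270--291.
\bibitem{GMR} D. Glasscock, J. Moreira and F. K. Richter, \emph{Additive and geometric
transversality of fractal sets in the integers}, arXiv:2007.05480.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc.
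Colloq. Publ. 53, 2004.
\bibitem{MR1} C. Mauduit and J. Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des
chiffres des nombres premiers}, Ann. of Math. 171 (2010), 1591--1646.
\bibitem{MR2} C. Mauduit and J. Rivat, \emph{Prime numbers along Rudin--Shapiro sequences},
J. Eur. Math. Soc. 17 (2015), 2595--2642.
\bibitem{Maynard1} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. 217 (2019),
127--218.
\bibitem{Maynard2} J. Maynard, \emph{Primes and polynomials with restricted digits}, Int.
Math. Res. Not. IMRN (2022), 10626--10648.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math.
Soc. (2) 8 (1974), 73--82.
\bibitem{Mullner} C. M\"ullner, \emph{Automatic sequences fulfill the Sarnak conjecture}, Duke
Math. J. 166 (2017), 3219--3290.
\bibitem{MS} C. M\"ullner and A. Shubin, \emph{Prime numbers in several bases},
arXiv:2612.37592.
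\bibitem{Pavlov} R. Pavlov, \emph{On subshifts with slow forbidden word growth},
arXiv:1912.06315.
\bibitem{Rosenfeld} M. Rosenfeld, \emph{Lower-bounds on the growth of power-free languages
over large alphabets}, arXiv:2008.05192.
\bibitem{Saavedra} V. Saavedra-Araya, \emph{Distribution of integers with digit restrictions
via Markov chains}, arXiv:2411.07418.
\bibitem{Swaenepoel} C. Swaenepoel, \emph{Prime numbers with a positive proportion of
preassigned digits}, Proc. London Math. Soc. 121 (2020), 83--151.
\bibitem{Thue} A. Thue, \emph{\"Uber unendliche Zeichenreihen}, Norske Vid. Selsk. Skr. I
Mat. Nat. Kl. 7 (1906), 1--22.
\end{thebibliography}
\end{document}
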